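\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}
\newtheorem{emp}[prop]{}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\kk}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
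\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\mmin}{\mu_{\min}}
\newcommand{\mmax}{\mu_{\max}}

\begin{document}

\title[Hyperbolic cyclic covers]{Existence of hyperbolic cyclic covers of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension, the degrees for which a cyclic cover of $\bP^n$ branched along a smooth hypersurface can be Brody hyperbolic. In these degrees almost every such cover is hyperbolic. For double covers the condition is that the branch locus has degree at least $4n+2$.
\end{abstract}

\maketitle

\section{Introduction}

A compact complex space is called \emph{Brody hyperbolic} when every holomorphic map from $\bC$ to it is constant. By \cite{bro78}, this is equivalent to Kobayashi hyperbolicity, and it is an open condition in smooth proper families for the Euclidean topology. Cyclic covers of projective space are among the simplest varieties on which to test it.

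Fix integers $n\geq1$, $m\geq 2$, $e\geq 1$ and put $d=me$. If a form $F$ of degree $d$ defines a smooth hypersurface in $\bP^n$, we write
\[
\pi:X_F=\{w^m=F(x_0,\dots,x_n)\}\longrightarrow\bP^n
\]
for the cyclic cover of degree $m$ branched along it. Liu \cite[Theorem 1.2]{liu17} proved that for $n=m=2$ some $X_F$ is Brody hyperbolic exactly when $d\geq10$. The case $d=10$ gives hyperbolic Horikawa surfaces. Earlier examples of hyperbolic cyclic covers appear in \cite{liu16}. For $m=d$, Roulleau and Rousseau \cite{rr13} showed that a very general $X_F$ is algebraically hyperbolic when $d\geq 2n+2$, and Brotbek and Deng \cite{bd19} showed that a general $X_F$ is Brody hyperbolic once $d$ exceeds a bound of order $n^{2n+6}$.

Two recent preprints of Guo, Hou and Xie go much further. The paper \cite{ghx-surf} proves the Green--Griffiths--Lang conjecture for surfaces, which makes the case $n=2$ a question about algebraic curves. The paper \cite{ghx} proves that, for $n\geq 9\cdot10^{13}$, almost every hypersurface in $\bP^n$ and almost every hypersurface complement is hyperbolic in the optimal range of degrees. Its Section 1.7 reports a companion paper which lowers the bound on $n$ to $13$ for hypersurfaces and $7$ for complements, leaving cases of small dimension open. It also announces, without stating a range, an extension of the method to cyclic covers. We have not seen these companion papers.

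Our first result extends Liu's theorem to all dimensions.

\begin{thm}\label{main}
Let $n\geq1$, and let $d\geq 2$ be even. Some double cover of $\bP^n$ branched along a smooth hypersurface of degree $d$ is Brody hyperbolic if and only if $d\geq 4n+2$.
\end{thm}

This is the case $m=2$ of a complete classification, in which existence is also strengthened to a statement about almost every branch locus.

\begin{thm}\label{main2}
Let $n\geq1$, $m\geq2$ and $d=me$. Some $X_F$ is Brody hyperbolic if and only if one of the following holds:
\begin{itemize}
\item $d-e\geq 2n+1$;
\item $d-e=2n$ and $m$ is prime to $6$.
\end{itemize}
In these cases the forms $F$ with $X_F$ Brody hyperbolic make up a Euclidean open subset of full Lebesgue measure in the space of forms of degree $d$. The same is true in the space of real forms.
\end{thm}

We do not prove that this open set contains a Zariski open set (see Remark \ref{finalrmk}).

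The ``only if'' parts come from preimages of lines. For the ``if'' parts we carry the variational method of Clemens, Ein and Voisin \cite{cle86,ein88,voi96} over to entire curves. An algebraic curve on a very general member of a family moves with that member. We obtain a substitute for entire curves in three steps. In step 1 we prove that, in the absence of rational curves, the positive part of the cotangent bundle along a Brody curve is conormal to an algebraic foliation to which a lift of the curve is tangent. In step 2 we approximate the leaves of this foliation, along a disc of radius $r$, by algebraic varieties of degree polynomial in $r$. These varieties depend on a fixed number of parameters, so a quantitative Sard theorem moves them at a cost polynomial in $r$. In step 3 we deduce a normal bundle inequality with an arbitrarily small error (Theorem \ref{transfer}). Since no constant is lost, no dimension or degree has to be excluded.
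\smallskip

\emph{Historical remark.} The idea of varying the equation, and discarding a null set of equations, to obtain variations of an entire curve is due to Guo, Hou and Xie \cite{ghx}. They approximate the curve itself, which takes an unbounded number of parameters and costs a constant that must be absorbed by the dimension or the degree. Foliations on jet spaces are used for surfaces in \cite{mcq98,ghx-surf}. Our step 1 adapts the algebraicity argument of Bost and Bogomolov--McQuillan \cite{bos01,bm16}, and Demailly's probabilistic count of jet differentials \cite{dem11} (see \cite{cad19} for an algebraic version). Step 2 is in the spirit of Yomdin's work on near-critical values \cite{yom83}. The moving line used when $d-e=2n$ is an analogue of the scrolls in \cite{cr19,cry22}.
\medskip

Section \ref{slopes} sets up slopes along a Brody curve and draws a consequence of the absence of rational curves. Section \ref{demailly} constructs the foliation. Section \ref{yomdin} proves the normal bundle inequality. In Section \ref{proofs} we prove Theorems \ref{main} and \ref{main2} and apply them to hypersurfaces that are cyclic covers (Corollary \ref{cychyp}).

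\subsection*{Notation}
We regard $\kk$ as a subfield of $\bC$. A point of $\bC^p$ is \emph{generic} if its coordinates are algebraically independent. A \emph{Brody curve} is a non-constant holomorphic map $f$ from $\bC$ with $|f'|\leq1$. Every compact Hermitian manifold that is not Brody hyperbolic contains one.

Let $\bD_r=\{|z|<r\}$. For a Hermitian holomorphic vector bundle $E$ on a neighborhood of $\overline{\bD}_r$ put $T(r,E)=\int_0^r\frac{ds}{s}\int_{\bD_s}c_1(E)$. Subbundles and quotients carry the induced metrics, so $T(r,\cdot)$ is additive. If $\sigma$ is a section of a line bundle $L$ with $\sigma(0)\neq0$, and $N(r,\sigma)$ is the counting function of its zeros, Jensen's formula gives
\begin{equation}\label{jensen}
0\leq N(r,\sigma)\leq T(r,L)+\log\sup_{|z|=r}|\sigma|-\log|\sigma(0)|.
\end{equation}

\section{Slopes along a Brody curve}\label{slopes}

\begin{emp}[\textit{Setup}]\label{setup}
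Let $B\subset\bA^p$ be Zariski open, and let $\cX\subset\bP^N\times B$ be an irreducible closed subvariety, smooth over $B$ of relative dimension $n\geq1$, all defined over $\kk$. Until the end of Section \ref{yomdin} we assume:
\begin{center}
\emph{for every generic $t$, the fiber $X_t$ contains no rational curve.}
\end{center}
We give $\cX$ the product of the Fubini--Study and Euclidean metrics. Fix a generic $t$ and a Brody curve $f:\bC\to X_t$, and put $T(r)=T(r,f^*\cO(1))$. Then $T(r)=O(r^2)$. Since $f$ does not extend to $\bP^1$, we have $\log r=o(T(r))$.

Let $w_1,\dots,w_N$ be the coordinates of $f$ in a standard affine chart that meets $f(\bC)$. Let $K$ be the field of meromorphic functions generated by $K_0=\kk(t,w)$ and all derivatives of the $w_i$, and write $\partial=d/dz$. This field is countable. Every $g\in K^*$ has characteristic $O(T(r))$, and $m(r,g'/g)=O(\log r)$ by the lemma on the logarithmic derivative.
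\end{emp}

A \emph{model} is a smooth projective variety $Y$ over $\kk$ together with a $\kk$-embedding $\kk(Y)\subset K$. A model is \emph{higher} than $Y$ if it has a morphism to $Y$ compatible with the embeddings. Each model receives a holomorphic map $f_Y:\bC\to Y(\bC)$ whose image lies in no proper subvariety defined over $\kk$.

Fix a sequence $r_j\to\infty$. There are countably many pairs consisting of a model $Y$ and a line bundle $L$ on it. After passing to a subsequence, all the limits
\[
\alpha(L)=\lim_j T(r_j,f_Y^*L)/T(r_j)
\]
exist. The function $\alpha$ is additive and compatible with pullback. It is non-negative on effective divisors by the first main theorem. Hence it is numerical, and it is a movable class on $Y_\bC$ by \cite{bdpp}. An effective divisor $D$ with $\alpha(D)=0$ is called \emph{negligible}. The next lemma is a form of McQuillan's tautological inequality \cite{mcq98}.

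\begin{lem}\label{logder}
For every model $Y$ and $k\geq1$ there are a higher model $Y'$ and a negligible divisor $D$ on $Y'$ with the following property. If $g\in\kk(Y)$ is regular at the image of a point $y\in Y'\setminus D$, then $\partial g,\dots,\partial^kg$ are rational functions on $Y'$ that are regular at $y$.
\end{lem}

\begin{proof}
By iteration we may assume $k=1$. The derivation $\partial$ is a $K$-point of $T_Y\subset\bP(\cO\oplus T_Y)$. Choose $Y'$ on which this point is a morphism to the projective bundle, and let $D$ be the pullback of the divisor at infinity. The curve $f_{Y'}$ misses $D$. So its characteristic with respect to $D$ is, up to $O(1)$, the mean of $\log^+|f_Y'|$ on $|z|=r$. This is $O(\log r)$, because $|f_Y'|\leq C\sum|g_i'/g_i|$, where the $g_i$ are the non-zero affine coordinates of $f_Y$ in a projective embedding.
\end{proof}

By a \emph{bundle} we mean a vector bundle on some model, identified with its pullbacks to higher models. We use the same letter for the $K$-vector space obtained from its generic fiber. Every $K$-subspace becomes a subbundle on a high enough model, so subspaces and quotients of bundles are bundles. Put $\deg E=\alpha(\det E)$. Let $\mmax(E)$ be the supremum of $\deg/\dim$ over the non-zero subspaces of $E$, and $\mmin(E)$ the infimum over its non-zero quotients. A $K$-linear map of bundles is \emph{bounded} if on some model it is regular outside a negligible divisor. We use the following facts freely.
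\begin{enumerate}[label=(S\arabic*)]
\item A bounded bijection does not decrease the degree. Hence bounded injections do not decrease $\mmax$, bounded surjections do not decrease $\mmin$, and a bounded map $E\to E'$ vanishes if $\mmin(E)>\mmax(E')$.
\item If $E'\subset E$, then $\mmin(E)\geq\min\{\mmin(E'),\mmin(E/E')\}$.
\item $\mmax(E\otimes E')\leq\mmax(E)+\mmax(E')$.
\end{enumerate}
Only (S3) needs comment. On a fixed model, $\alpha$ defines the usual extremal slopes $\mmax^\alpha$ and $\mmin^\alpha$ of torsion-free sheaves on $Y_\bC$. Harder--Narasimhan filtrations of sheaves defined over $\kk$ are defined over $\kk$, by uniqueness. It follows that $\mmax(E)$ is the supremum of $\mmax^\alpha(E)$ over all models carrying $E$. Finally, $\mmax^\alpha$ is additive for tensor products \cite[Theorem 4.2]{gkp}.

We also need the following theorem.

\begin{thm}[{\cite[Theorem 1.1]{cp19}}]\label{cp}
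If a foliation on a complex projective manifold has $\mmin^\alpha>0$ for a movable class $\alpha$, then its leaves are algebraic and the closure of a general leaf is rationally connected.
\end{thm}

Let $\Omega=\Omega_{K/\kk}$. For a subfield $F\subset K$ we write $\Omega_F$ for the $K$-span of $dF$ in $\Omega$. If $Y$ is a model with function field $F$, its cotangent bundle $\Omega_Y$ is a bundle structure on $\Omega_F$. We write $E_Y$ for a subspace $E\subset\Omega_F$ with the induced structure. If $Y'$ is higher than $Y$, the identity $E_Y\to E_{Y'}$ is bounded. A subspace $\cN\subset\Omega$ is \emph{integrable} if $d\cN\subset\cN\wedge\Omega$.

\begin{lem}\label{leaf}
Let $\cN\subset\Omega$ be integrable and contain all $dt_i$. Order the $w_i$ so that $dw_1,\dots,dw_h$ are a basis of the image of $\Omega_{K_0}$ in $\Omega/\cN$. Extend $u_1=w_1,\dots,u_h=w_h$ to a family $(u_i)$ in $K$ whose differentials are a basis of $\Omega/\cN$, and define derivations $\delta_i$ of $K$ by $dg\equiv\sum_i\delta_ig\,du_i$ modulo $\cN$. Then the $\delta_i$ commute. Moreover, writing $\delta^\beta=\delta_1^{\beta_1}\cdots\delta_h^{\beta_h}$, we have $\delta_i\delta^\beta w_j=0$ for all $i>h$, all $j$ and all $\beta\in\bN^h$.
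\end{lem}

\begin{proof}
Applying $d$ to the defining congruence gives $\sum\delta_j\delta_ig\,du_j\wedge du_i=0$ in $\bigwedge^2(\Omega/\cN)$. So the $\delta_i$ commute. For $i>h$ we have $\delta_iw_j=0$, and the last assertion follows.
\end{proof}

Fix $\eps>0$. Let $\cN_\eps$ be the union of all finite-dimensional $E\subset\Omega$ such that $\mmin(E_Y)>-\eps$ for some model $Y$. The sum of two such subspaces is another one, so $\cN_\eps$ is a subspace.

\begin{lem}\label{negative}
For every model $Y$, the bundle $\overline\Omega_Y=\Omega_Y/(\Omega_Y\cap\cN_\eps)$ satisfies $\mmax(\overline\Omega_Y)\leq-\eps$. The space $\cN_\eps$ is integrable and contains all $dt_i$.
\end{lem}

\begin{proof}
Suppose that $\mmax(\overline\Omega_Y)>c>-\eps$. Take $G\subset\overline\Omega_Y$ of least dimension with $\deg G>c\dim G$. Then $\mmin(G)\geq c$. Let $\widetilde G\subset\Omega_Y$ be its preimage. Choose $E\supset\Omega_Y\cap\cN_\eps$ and a higher model $Y'$ with $\mmin(E_{Y'})>-\eps$. The surjection $G\to(\widetilde G+E)_{Y'}/E_{Y'}$ is bounded, so (S2) gives $\widetilde G\subset\cN_\eps$. This is a contradiction.

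Now let $\mmin(E_Y)>-\eps$, and let $Y'$ be a model on which $E$ is a subbundle of the pullback of $\Omega_Y$. The map $\omega\mapsto d\omega$ from $E_Y$ to $\bigwedge^2\overline\Omega_{Y'}$ is $K$-linear and bounded. Its target has $\mmax\leq-2\eps$ by (S3), so it vanishes. Thus $\cN_\eps$ is integrable. Finally $t_i$ is constant along $f$, so the bundle $t_i^*\Omega_{\bP^1}$ has degree zero, and $dt_i\in\cN_\eps$.
\end{proof}

\begin{prop}\label{semipos}
For every $\eps>0$ there are a finite-dimensional subspace $E\supset\Omega_{K_0}$ of $\Omega$ and a model $Y$ with $\mmin(E_Y)>-\eps$.
\end{prop}

\begin{proof}
Apply Lemma \ref{leaf} to $\cN_\eps$. We must show that $h=0$. Assume $h\geq1$.
\smallskip

\textbf{Step 1.} \emph{The formal leaf is algebraic.}

Put $\hat w=\sum_\beta\delta^\beta w\,U^\beta/\beta!\in K[[U_1,\dots,U_h]]^N$. For $s\in K[W_1,\dots,W_N]$ write $\hat s=s(\hat w)$. Let $\cH$ be the trivial bundle of polynomials of degree at most $\nu$, let $\cH^j=\{s\in\cH:\operatorname{ord}\hat s\geq j\}$, and put $\gr^j=\cH^j/\cH^{j+1}$. Let the $\delta_i$ act on coefficients. By Lemma \ref{leaf},
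\begin{equation}\label{spencer}
\widehat{\delta_is}=\delta_i\hat s-\frac{\partial\hat s}{\partial U_i}\quad(i\leq h),\qquad
\widehat{\delta_is}=\delta_i\hat s\quad(i>h).
\end{equation}
Take a model $Y$ on which $\cH^{j+1}$ is a subbundle. By \eqref{spencer}, its second fundamental form $s\mapsto\sum\delta_is\otimes du_i$ induces a bounded injection $\gr^{j+1}\to\gr^j\otimes\overline\Omega_Y$. As $\gr^0=\cO(\nu)$ has degree $\nu$, we get $\mmax(\gr^j)\leq\nu-j\eps$.

The quotient $\cH/\bigcap_j\cH^j$ of a trivial bundle has non-negative degree, so $\sum_j(\nu-j\eps)\dim\gr^j\geq0$. Thus the indices $j\leq2\nu/\eps$ account for at least half of its dimension, which is therefore $O(\nu^h)$. Hence the ideal $\{s:\hat s=0\}$ defines a variety of dimension at most $h$, and this variety contains the point $w$. By \eqref{spencer} the ideal is stable under all $\delta_i$, so they kill the coefficients of its reduced Gr\"obner basis.

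Let $F$ be generated over $K_0$ by these coefficients. Let $F_1$ be the algebraic closure in $F$ of the field generated by them and $t$. Then $\operatorname{trdeg}(F/F_1)\leq h$ and $\Omega_{F_1}\subset\cN_\eps$. As $\Omega_F$ has dimension at least $h$ modulo $\cN_\eps$, we conclude that
\[
F=F_1(w),\qquad\operatorname{trdeg}(F/F_1)=h,\qquad\Omega_F\cap\cN_\eps=\Omega_{F_1}.
\]

\textbf{Step 2.} \emph{The leaf is rationally connected.}

By \cite[Theorem 2.1]{ak00}, the extension $F/F_1$ is realized by a toroidal morphism $g:Y\to Y_1$ of models with simple normal crossing boundaries. Let $\Delta_1$ be the boundary of $Y_1$ and $\Delta=g^{-1}(\Delta_1)_{\mathrm{red}}$. Since $g$ is locally monomial, $\cE=\Omega_Y(\log\Delta)/g^*\Omega_{Y_1}(\log\Delta_1)$ is locally free. We claim that $\mmax(\cE)\leq-\eps$.

Cover $Y$ by finitely many open sets on which $g^*\Delta_1$ has an equation $s\in F_1$, and on which $\cE$ is generated by regular forms and forms $dx/x$, with $x$ an equation of a component of $\Delta$. Fix $k\geq1$. Choose a higher model $Y'$ on which all the functions $x^as^{-b}$ with $0\leq a,b\leq k$ are morphisms to $\bP^1$. Let $v$ be the order along a prime divisor on a model higher than $Y'$, centered in one of our open sets, and suppose $v(x)>0$. Then $v(x)\leq v(s)$. By Dirichlet's approximation theorem there are $1\leq a\leq k$ and $0\leq b\leq k$ such that $y=(x^as^{-b})^{\pm1}$ satisfies $0\leq v(y)\leq v(s)/k$. The function $y$ is regular at the center of $v$ on $Y'$, and $dx/x\equiv\pm dy/(ay)$ modulo $\cN_\eps$. So the poles of the injection $\cE\to\overline\Omega_{Y'}$ are bounded by $\frac1kg^*\Delta_1$. This gives $\mmax(\cE)\leq-\eps+\alpha(\Delta_1)/k$, and the claim follows.

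The foliation defined by $g$ is the saturation of $\cE^*\subset T_Y$, so it has $\mmin^\alpha\geq\eps$. By Theorem \ref{cp}, a general fiber of $g$ is rationally connected. A very general fiber is birational to an $h$-dimensional subvariety of $X_{t'}$ with $t'$ generic. This contradicts our assumption.
\end{proof}

\section{Demailly's method}\label{demailly}

The next lemma is a version of Demailly's existence theorem for jet differentials \cite{dem11}. The distribution involved may be singular. We therefore count sections on the full jet space and then take initial forms.

\begin{lem}\label{symbol}
Let $Y$ be a model with function field $F$. Suppose that $y_1,\dots,y_\gamma\in F$, with $\gamma\geq1$, satisfy:
\begin{enumerate}[label=(\alph*)]
\item the elements $\partial^jy_i$ with $j\geq1$ are algebraically independent over $F$;
\item $\partial F\subset F+\sum_iF\,\partial y_i$.
\end{enumerate}
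Let $C\subset\Omega_Y$ be spanned by the rational $1$-forms $\omega$ on $Y$ with $\omega(\partial)\in F$. Then $\deg(\Omega_Y/C)\leq0$.
\end{lem}

\begin{proof}
Put $b=\dim Y$ and $q=b-\gamma$. Choose a basis $\omega_1,\dots,\omega_b$ of the rational $1$-forms on $Y$ such that the first $q$ span $C$ and the others are the $dy_i$. On a birational model $Y'\to Y$, this basis spans a flag of subbundles of the pullback of $\Omega_Y$, with successive quotients $L_1,\dots,L_b$. We write line bundles additively. We must prove that $\sum_{i>q}\alpha(L_i)\leq0$. Fix an ample $\bQ$-divisor $H$ on $Y'$ and a small $\eta>0$.

Let $J_k\to Y$ be the bundle of $k$-jets of parametrized curves, and let $\sD$ be the total derivative. Put $X_{i,1}=\omega_i(\sD)-\omega_i(\partial)$ for $i\leq q$, put $X_{i,1}=\omega_i(\sD)$ for $i>q$, and put $X_{i,j}=\sD^{j-1}X_{i,1}$. The $X_{i,j}$ with $j\leq k$ are coordinates on the generic fiber of $J_k$. The jet of $f_Y$ is a $K$-point $\xi$ of this fiber. At $\xi$ the coordinates with $i\leq q$ vanish, and the others are algebraically independent over $F$.

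Let $\cA$ be the pullback to $Y'$ of the vector bundle of functions on $J_k$ of weight at most $M$, where a $j$-th derivative has weight $j$. Its generic fiber has as a basis the monomials $X^a$ with $\sum j\,a_{i,j}\leq M$. Write $|a_i|=\sum_ja_{i,j}$. The Green--Griffiths filtration, refined by our flag, filters $\cA$ by subbundles with one quotient $\sum_i|a_i|L_i$ for each exponent $a$. Put
\[
\lambda_k=\sum_{j\leq k}\frac1j,\qquad\theta=\frac{M\lambda_k}{bk},\qquad G=\theta\Big(H-\sum_{i=1}^bL_i\Big),\qquad R=\theta^b\rk\cA.
\]
In all estimates, first $M\to\infty$ through sufficiently divisible integers, and then $k\to\infty$.
\smallskip

\textbf{Step 1.} \emph{The distribution of exponents.}

Choose $a$ uniformly at random. As $M\to\infty$, the vector $(j\,a_{i,j}/M)$ equidistributes in a simplex. So $(|a_i|/\theta)_i$ converges in law to $(Z_i)_i$, where
\[
Z_i=\frac{bk}{S}\cdot\frac1{\lambda_k}\sum_{j\leq k}\frac{e_{i,j}}j,\qquad S=e_0+\sum_{i,j}e_{i,j},
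\]
and $e_0,e_{i,j}$ are independent exponential variables of mean $1$. As $k\to\infty$, we have $Z_i\to1$ in every $L^s$ with $s<\infty$. For every $u>0$, Chernoff's bound gives
\[
\operatorname{Prob}\Big(\sum_j\frac{e_{i,j}}j\leq(1-\tfrac\eta2)\lambda_k\Big)\leq e^{u(1-\eta/2)\lambda_k}\prod_{j\leq k}\Big(1+\frac uj\Big)^{-1}=O(k^{-u\eta/2}).
\]
The probability that $S\geq(1+\eta/2)bk$ is exponentially small. So the proportion of exponents with some $|a_i|<(1-\eta)\theta$ decays faster than any power of $k$.
\smallskip

\textbf{Step 2.} \emph{Choice of a section.}

The quotients of the filtration of $\cA\otimes G$ are the line bundles $\theta\big(H+\sum(|a_i|/\theta-1)L_i\big)$. Their cohomology has dimension $O((\theta+\sum|a_i|)^b)$. When all $|a_i|/\theta$ are close to $1$, Fujita vanishing and Riemann--Roch give $h^1=0$ and $h^0\geq2c\,\theta^b$, with $c>0$ depending only on $H$. Since $h^0-h^1$ is superadditive in exact sequences, Step 1 yields
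\[
h^0(Y',\cA\otimes G)\geq cR.
\]

Let $\cI\subset\cA$ be the saturated subsheaf spanned by the monomials with $\sum_{i\leq q}|a_i|>(q+\eta)\theta$. Its rank is $o(\rk\cA)$. The induced filtration of $\cI$ has $\rk\cI$ non-zero quotients, each contained in the corresponding line bundle. By the Cauchy--Schwarz inequality, $h^0(\cI\otimes G)=o(R)$.

There are rational vector fields $\chi_i$ on $Y$ with $\sD g=\chi_0g+\sum_i(\chi_ig)X_{i,1}$ for $g\in F$. Hence there is a divisor $\Delta$, independent of $k$, such that for $g$ regular the coefficients of $\sD^jg$ in the basis $X^a$ have poles bounded by $j\Delta$. Each coefficient of a section of $\cA\otimes G$ is therefore a section of $G+M\Delta$. It lies in a space of dimension $O(M^b)=O(k^b\theta^b)$. By Step 1, the vanishing of all coefficients with some $|a_i|<(1-\eta)\theta$ amounts to $o(R)$ linear conditions.

So there is a section $s$ of $\cA\otimes G$ which does not lie in $\cI\otimes G$ and all of whose monomials satisfy $|a_i|\geq(1-\eta)\theta$ for every $i$.
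\smallskip

\textbf{Step 3.} \emph{The initial form.}

View $s$ as a polynomial in the $X_{i,j}$ with $i\leq q$, and let $l\leq(q+\eta)\theta$ be its lowest degree. No non-zero coefficient of this polynomial vanishes at $\xi$. Thus $s$ has order exactly $l$ at $\xi$ along the fiber, and its initial form involves only the $dX_{i,j}$ with $i\leq q$.

By Lemma \ref{logder}, $\xi$ is a morphism to $J_k$ outside a negligible divisor on some model higher than $Y'$. There the initial form is a regular section of $G\otimes\operatorname{Sym}^l\xi^*\Omega_{J_k/Y}$. The $dX_{i,j}$, ordered first by $j$ and then by $i$, generically span a flag of subbundles of $\xi^*\Omega_{J_k/Y}$ with quotients $L_i$. So the lexicographically highest term of the initial form is a non-zero section of $G+\sum_{i\leq q}b_iL_i$, regular outside a negligible divisor, where $b_i\geq(1-\eta)\theta$ and $\sum b_i=l$. This line bundle has non-negative degree, and $b_i/\theta=1+O(\eta)$. Hence
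\[
\sum_{i>q}\alpha(L_i)\leq\alpha(H)+O(\eta).
\]
Let $\eta$ and $H$ tend to zero.
\end{proof}

The Lie derivative makes $\partial$ act on $\Omega$, by $\partial(a\,dg)=\partial a\,dg+a\,d\partial g$. Let $\tau\subset\Omega$ be the subspace of forms whose successive derivatives span a finite-dimensional space.

\begin{prop}\label{torsion}
The space $\tau$ is finite-dimensional. It contains every finite-dimensional $G\subset\Omega$ such that $\mmin(G_Y)>0$ for some model $Y$.
\end{prop}

\begin{proof}
For $E\subset\Omega$ write $E^{(k)}=E+\partial E+\dots+\partial^kE$. Let $K_k$ be generated over $K_0$ by the derivatives of $w$ of order at most $k$, and put $W_k=\Omega_{K_k}=W_0^{(k)}$. The maps $W_k/W_{k-1}\to W_{k+1}/W_k$ induced by $\partial$ are $K$-linear and surjective. So for $k\geq k_0$ they are isomorphisms between spaces of some dimension $\gamma$. Define the \emph{order} of $E$ as the least $k$ with $E\subset W_k$. Differentiation raises any order $\geq k_0$ by exactly one. In particular $\tau\subset W_{k_0}$.

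Suppose that $\mmin(G_Y)\geq c>0$ and $G\not\subset\tau$. Then $\gamma\geq1$. By Lemma \ref{logder}, the $K$-linear surjection $\partial:G_Y\to G^{(1)}_{Y'}/G_{Y'}$ is bounded for a suitable model $Y'$. Hence $\mmin(G^{(1)}_{Y'})\geq c$, and we may replace $G$ by any $G^{(k)}$.

Fix $0<\eps<c/\gamma$, and let $E'\supset W_0$ be given by Proposition \ref{semipos}. We may assume that the order $a$ of $G$ exceeds both $k_0$ and the order of $E'$. Put $E=E'+G$, and choose a model $Y_0$ with
\[
\mmin(G_{Y_0})\geq c,\qquad\mmin(E_{Y_0})>-\eps.
\]
We have $W_k\subset E^{(k)}\subset W_{k+a}$. So the non-increasing sequence $\dim E^{(k)}/E^{(k-1)}$ is eventually equal to $\gamma$. The $K$-linear surjection
\[
\sigma_k:E\longrightarrow E^{(k)}/E^{(k-1)},\qquad\omega\longmapsto\partial^k\omega,
\]
is non-zero on $G$, since $G^{(k)}$ has order $k+a$. We will identify its target, for large $k$, with a bundle $\Omega_Z/C$ as in Lemma \ref{symbol}, in such a way that $\sigma_k:E_{Y_0}\to\Omega_Z/C$ is bounded. Then $\sigma_k(G)$ has degree at least $c$, and the quotient by it has degree at least $-\gamma\eps$. This contradicts Lemma \ref{symbol}.

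Let $Y_1$ be a model on which $E$ is a subbundle of the pullback of $\Omega_{Y_0}$. Choose frames of this subbundle over a finite open cover of $Y_1$, with each frame element written as $\omega=\sum_ic_i\,dx_i$ for functions $c_i,x_i$ regular on its open set. All these functions lie in some $K_b$ with $b\geq a$. For $j>2b$ put
\[
g_{\omega,j}=\sum_i\sum_{l=0}^b\binom jl\,\partial^lc_i\,\partial^{j-l}x_i .
\]
By Leibniz's rule, $dg_{\omega,j}\equiv\partial^j\omega$ modulo $W_{j-1}$. Hence for $k\geq3b$ the field $F_k=K_k(g_{\omega,j}:2b<j\leq k)$ satisfies $\Omega_{F_k}=E^{(k)}$.

Fix a large $k$ and put $F=F_k(\partial F_{k-1})$. We still have $\Omega_F=E^{(k)}$. Choose $y_1,\dots,y_\gamma\in F$ whose differentials are a basis of $E^{(k)}/E^{(k-1)}$. Then the $d\partial^jy_i$ are a basis of $E^{(k+j)}/E^{(k+j-1)}$, which gives condition (a) of Lemma \ref{symbol}. Every element of $dF$ is an $F$-linear combination of $dF_{k-1}$ and the $dy_i$. This gives condition (b), with $C=E^{(k-1)}$.

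Let $Z$ be a model with function field $F$ on which all $g_{\omega,k}$ are morphisms to $\bP^1$. Take a model higher than $Z$ that satisfies Lemma \ref{logder} for $Y_1$ and $k$. Consider a point of it that lies outside the negligible divisor and over the open set where $\omega$ is a frame element. There $g_{\omega,k}$ is finite, so $dg_{\omega,k}$ is a regular section of the pullback of $\Omega_Z$. It represents $\sigma_k(\omega)$. Thus $\sigma_k$ is bounded.
\end{proof}

\begin{defn}
A \emph{foliated chart} consists of the following data over $\kk$:
\begin{itemize}
\item an irreducible closed subvariety $Y\subset\bA^a$;
\item a morphism $(w,t):Y\to\cX\cap(\bA^N\times B)$ whose components are among the coordinates of $\bA^a$, where $\bA^N\subset\bP^N$ is a standard chart with its coordinates in some order;
\item commuting derivations $\delta_1,\dots,\delta_h$ of $\kk[Y]$, with $h\geq1$, which kill $t$ and are dual to $dw_1,\dots,dw_h$.
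\end{itemize}
There are only countably many foliated charts.
\end{defn}

\begin{cor}\label{foliation}
For every $\eps>0$ there are a holomorphic subbundle $P\subset f^*\Omega_\cX$, a foliated chart $Y$, and a meromorphic lift $y(z)$ of $f$ to $Y$ given by an embedding $\kk[Y]\subset K$, such that:
\begin{enumerate}[label=(\alph*)]
\item $T(r_j,P)\geq T(r_j,f^*K_{X_t})-\eps T(r_j)$ for large $j$;
\item $P$ annihilates $f'$ and the tangent vectors $(\delta_lw,0)$ to $\cX$;
\item every function $g=\delta^\beta w_i$ satisfies $\partial g=\sum_{l\leq h}\delta_lg\,\partial w_l$ along $y(z)$.
\end{enumerate}
\end{cor}

\begin{proof}
A smooth compactification of $\cX$ makes $V=f^*\Omega_\cX$ a bundle, of degree $\lim T(r_j,f^*K_{X_t})/T(r_j)$. Fix $0<c<\eps/\dim V$. Let $P\subset V$ be of least dimension with $\deg P-c\dim P\geq\deg V-c\dim V$. Then (a) holds, and $\mmin(P)\geq c$ unless $P=0$. By Proposition \ref{torsion}, the image of $P$ in $\Omega$ lies in $\tau$. Contraction with $\partial$ is a bounded map $P\to\cO$ by Lemma \ref{logder}, so it vanishes. Thus the image of $P$ lies in
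\[
\cN=\{\omega\in\tau:\omega(\partial)=0\}.
\]

We check that $\cN$ is integrable; the corresponding fact for $\tau$ is familiar in control theory \cite{amp95}. The map $d:\tau\to\bigwedge^2(\Omega/\tau)$ is $K$-linear and commutes with $\partial$. Let $I$ be its image, and let $U\subset\Omega/\tau$ be the span of all contractions of elements of $I$. Then $U$ is finite-dimensional and $\partial I\subset I\subset\bigwedge^2U$. Taking the component of $\partial I$ in $U\otimes((\Omega/\tau)/U)$ shows that $\partial U\subset U$. Hence $U=0$ by the definition of $\tau$, and $\tau$ is integrable. If $\cN\neq\tau$, choose $\eta\in\tau$ with $\eta(\partial)=1$. For $\omega\in\cN$ write $d\omega\equiv\eta\wedge\zeta$ modulo $\cN$. The contraction of $d\omega$ with $\partial$ is $\partial\omega\in\cN$. So $\zeta\equiv\zeta(\partial)\eta$, and $d\omega\equiv0$.

The space $\cN$ contains the $dt_i$. It has a basis defined over a finitely generated field $F\supset K_0$. Apply Lemma \ref{leaf}, choosing the $u_i$ so that those lying in $F$ give a basis of $\Omega_F/\cN$. Then $\delta_1,\dots,\delta_h$ preserve $F$. After one element is inverted in a finitely generated subalgebra with fraction field $F$, they preserve that algebra. This gives $Y$. Assertion (b) is clear. Assertion (c) follows by contracting $dg\equiv\sum_{l\leq h}\delta_lg\,dw_l$ with $\partial$. It forces $h\geq1$, since $f$ is not constant.
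\end{proof}

\section{Yomdin's method}\label{yomdin}

We begin with a Sard theorem for logarithmic derivatives.

\begin{lem}\label{sard}
For given $p$ and $a$ there is a constant $C$ with the following property. Let $\Lambda\geq2$, and let $\Phi$ be a set of at most $\Lambda$ polynomials of degree at most $\Lambda$ in $(t,x,y)\in\bC^p\times\bC^a\times\bC^a$. Let $\mathbf e$ be a standard basis vector of $\bC^p$. Then there is a semialgebraic set $\cB\subset\bC^p$, meeting each real line parallel to $\mathbf e$ in length at most $\Lambda^{-2}$, such that the following holds. For every $t\notin\cB$ and every $x$ there is $\dot x$ such that for every $y$ there is $\dot y$ with
\begin{equation}\label{logbound}
|d\phi_{(t,x,y)}(\mathbf e,\dot x,\dot y)|\leq\Lambda^C|\phi(t,x,y)|\qquad\text{for all }\phi\in\Phi.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\Phi$ contains the coordinates of $x$ and $y$. Replace $\Lambda^C$ in \eqref{logbound} by a number $A>0$, and let $\cB$ be the set of $t$ for which the assertion fails. Below, ``polynomial'' means bounded by a power of $\Lambda$ that depends only on $p$ and $a$.

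For given $(t,x,y)$, the admissible $\dot x$ form a compact convex set. By Helly's theorem, $t\in\cB$ if and only if there are $x,y_0,\dots,y_{2a}$ with no common admissible $\dot x$. This is a first-order condition in a bounded number of real variables. In a bounded number of variables, quantifier elimination and cylindrical decomposition produce polynomially many polynomials of polynomial degree, whatever the coefficients are \cite[Chapter 11]{bpr}.

Restrict to a line $t=t_0+s\mathbf e$ with $s\in\bR$. Apart from finitely many points, $\cB$ is then a union of polynomially many intervals, on each of which there is a $C^1$ semialgebraic choice $x(s),y_i(s)$ of polynomial complexity. At every $s$ the derivative of this choice violates one of the inequalities. So $|g'(s)|>A|g(s)|$, where $g$ is the real or imaginary part of some $\phi(t,x(s),y_i(s))$.

Each such $g$ satisfies a non-trivial equation $\sum c_i(s)g^i=0$ of degree at most $k$, with $k\geq2$ polynomial. Discard the $s$ within $4k/A$ of a complex zero of a non-zero $c_i$. Elsewhere, for non-zero $c_i$ and $c_j$, the function $h_{ij}=\frac1{j-i}\log|c_i/c_j|$ satisfies $|h_{ij}'|\leq A/2$. Where $g\neq0$, comparing the two largest terms of the equation shows that $\log|g|$ is within $\log k$ of some $h_{ij}$. On an interval where $g\neq0$ and $|g'|>A|g|$, each difference $\log|g|-h_{ij}$ is monotone with slope at least $A/2$ in absolute value. So this interval has length at most $4(k+1)^2\log k/A$. There are polynomially many maximal intervals of this kind. Hence $\cB$ meets the line in length at most a polynomial divided by $A$.
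\end{proof}

We say that the origin is \emph{general} for $f$ if no element of $K^*$ has a zero or a pole there. This holds for all but countably many translates of $f$.

\begin{thm}\label{transfer}
In Setup \ref{setup} there is a null set $\Sigma\subset B(\bC)$, with $\Sigma\cap\bR^p$ null in $\bR^p$, that has the following property. Let $t\notin\Sigma$, let $f$ be a Brody curve in $X_t$ for which the origin is general, and let $\eps>0$. Then every unbounded set of radii contains arbitrarily large $r$ for which $f^*T_\cX$ has a quotient bundle $Q$ on $\overline\bD_r$ with
\[
\rk Q\leq n-1,\qquad T(r,Q)\leq-T(r,f^*K_{X_t})+\eps T(r).
\]
\end{thm}

\begin{proof}
\textbf{Step 1.} \emph{The null set.}

Fix a foliated chart $Y$ and write $u=(w_1,\dots,w_h)$. For $y\in Y(\bC)$ put
\[
\varphi_y(u)=\sum_{\beta}\delta^\beta w(y)\,\frac{(u-u(y))^\beta}{\beta!}\in\bC^N .
\]
The first $h$ components of $\varphi_y(u)$ are $u$. The map comes from the flow of polynomial vector fields. So it is holomorphic and bounded by $(2+|y|)^C$ for $|u-u(y)|\leq(2+|y|)^{-C}$. Let $\tilde\varphi_y$ be its Taylor polynomial of degree $5$ at $u(y)$.

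For a large integer $\nu$ put
\[
\lambda=\nu^{1/(4h)},\qquad\rho=e^{-\lambda^2},\qquad M=\lfloor c\,\nu\lambda^4\rfloor,
\]
with $c>0$ so small that $M^h<\binom{\nu+h+1}{h+1}$. For each $i>h$, linear algebra gives a non-zero polynomial $s_i(x;u,W)$ of degree at most $\nu$ in $(u,W)\in\bC^{h+1}$, with coefficients in $\kk[Y]$, such that for all $x\in Y$
\begin{equation}\label{siegel}
s_i\big(x;u,\varphi_{x,i}(u)\big)=O(|u-u(x)|^M).
\end{equation}
By Cramer's rule, the coefficients can be taken to be polynomials in $x$ of degree $\nu^{O(1)}$. Define
\[
S_i(x,y;U,V)=s_i\big(x;\,u(y)+\rho U,\ \tilde\varphi_{y,i}(u(y)+\rho U)+\rho^5V\big).
\]
Let $\Phi_\nu$ consist of the coefficients of the $S_i$ as polynomials in $(U,V)$, the coordinates of $y$, generators of the ideal of $Y$ in the variable $y$, and the components of $t(y)-t$. Lemma \ref{sard} applies with $\Lambda$ a fixed power of $\nu$ and gives sets $\cB_\nu$. By the Borel--Cantelli lemma, $\limsup_\nu\cB_\nu$ is null on each real line parallel to $\mathbf e$. Let $\Sigma$ be the union of these sets, over all charts and all $\mathbf e$, with the set of non-generic points. It is null in $\bC^p$ and in $\bR^p$ by Fubini's theorem.

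Now let $t\notin\Sigma$, and let $f$ and $\eps$ be given. Take the $r_j$ in the given set of radii, and apply Corollary \ref{foliation} with $\eps/2$. Write $y(z)=(g_1,\dots,g_a)/g_0$ with $g_0(0)=1$ and all $g_i$ entire of finite order. Fix $\kappa\geq1$ such that $\log|g_i|\leq r^\kappa$ on $\bD_{3r}$ for large $r$. For a large $r$ put
\[
\nu=\lceil r^{4h(\kappa+3)}\rceil,\qquad\sigma=\rho^{3/2},\qquad\cG=\{z\in\overline\bD_r:|g_0(z)|\geq e^{-\lambda}\}.
\]
Then $\lambda\geq r^{\kappa+3}$. The symbol $\lesssim$ denotes an inequality up to a factor $e^{O(\lambda)}=\rho^{-o(1)}$. Within distance $\sigma$ of $\cG$ we have $|y|,|y'|\lesssim1$. We abbreviate $\varphi_{y(z)}$ to $\varphi_z$ and $u(y(z))$ to $u(z)$. By Corollary \ref{foliation}(c), the function $\varphi_z(u)$ is locally independent of $z$.
\smallskip

\textbf{Step 2.} \emph{The algebraic approximation persists over $\cG$.}

Put $x=y(0)$ and fix $i>h$. The polynomial $s=s_i(x;\cdot)$ is non-zero because the origin is general. Multiplying $s_i$ by a constant, we assume that the largest coefficient of $s$ has modulus $1$. Write $S_z=S_i(x,y(z);\cdot)$, and let $\|\cdot\|$ be the supremum on the unit polydisc. Thus $\|S_z\|$ is the supremum of $|s|$ on the box
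\[
\mathsf B_z=\{(u,W):|u-u(z)|_\infty\leq\rho,\ |W-\tilde\varphi_{z,i}(u)|\leq\rho^5\}.
\]
We claim that
\begin{equation}\label{nondeg}
\|\partial S_z/\partial V\|\geq\tfrac12\|S_z\|\qquad(z\in\cG).
\end{equation}

The box contains a polydisc of radius $e^{-O(\lambda)}\rho^5$ whose center has size $\lesssim1$. Since $\deg s\leq\nu$, this gives $\|S_z\|\geq\rho^{6\nu}$. Expand
\[
s(u,\varphi_{z,i}(u))=\sum_\beta c_\beta(z)\frac{(u-u(z))^\beta}{\beta!}.
\]
We have $c_\beta'=\sum_lc_{\beta+1_l}w_l'$, where $1_l$ is the $l$-th unit multi-index. By \eqref{siegel}, $c_\beta$ therefore vanishes at $0$ to order at least $M-|\beta|$. For $|\beta|\leq7\nu$, the function $c_\beta$ is a polynomial in $y(z)$ of degree $O(\nu)$ with coefficients of size $\nu^{O(\nu)}$. Clear its denominator by a power of $g_0$ and apply the Schwarz lemma on $\bD_{2r}$. This gives $|c_\beta|\leq2^{-M}e^{O(\nu\lambda)}$ on $\cG$. By Cauchy's estimates, the terms with $|\beta|>7\nu$ contribute at most $\rho^{7\nu}e^{O(\nu\lambda)}$ when $|u-u(z)|_\infty\leq\rho$. For such $u$ we conclude that
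\[
|s(u,\varphi_{z,i}(u))|=o(\rho^{6\nu})=o(\|S_z\|).
\]
Since $|\varphi_z-\tilde\varphi_z|\lesssim\rho^6$ there, it follows that $\|S_z(\cdot,0)\|=o(\|S_z\|)$. This implies \eqref{nondeg}.
\smallskip

\textbf{Step 3.} \emph{Local variations almost agree.}

Fix $\mathbf e$. For large $r$ we have $t\notin\cB_\nu$. So Lemma \ref{sard} provides one vector $\dot x$, and a vector $\dot y(z)$ for each $z\in\cG$. A dot denotes the derivative along $(\mathbf e,\dot x,\dot y(z))$. By the choice of $\Phi_\nu$, the vector $\dot y(z)$ is tangent to $Y$, it lifts $\mathbf e$, and $|\dot y_l|\leq r^C|y_l|$ for each coordinate. Thus $(\dot w,\mathbf e)$ is a tangent vector to $\cX$ of length $r^{O(1)}$. Moreover $\|\dot S_z\|\lesssim\|S_z\|$.

Let $\psi_z(u)$ be the derivative of $\tilde\varphi_y(u)$ along $\dot y(z)$, with $u$ held fixed. It is a polynomial map of degree at most $5$ whose first $h$ components vanish, and
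\begin{equation}\label{value}
\psi_z(u(z))=\dot w-\sum_{l\leq h}\dot w_l\,\delta_lw .
\end{equation}
By the chain rule,
\[
\dot S_z=\Big(\dot s+\psi_{z,i}\frac{\partial s}{\partial W}\Big)+\rho^{-1}\sum_{l\leq h}\dot w_l\frac{\partial S_z}{\partial U_l},
\]
where the bracket is evaluated at the point of $\mathsf B_z$ with coordinates $(U,V)$. Bernstein's inequality now gives
\begin{equation}\label{box}
\Big|\dot s+\psi_{z,i}\frac{\partial s}{\partial W}\Big|\lesssim\rho^{-1}\|S_z\|\qquad\text{on }\mathsf B_z.
\end{equation}
The polynomial $\dot s$ does not depend on $z$.

Let $z,z'\in\cG$ with $|z-z'|\leq\sigma$. Then $|u(z)-u(z')|\lesssim\rho^{3/2}$, and $|\tilde\varphi_z-\tilde\varphi_{z'}|\lesssim\rho^6$ over both boxes. So each of $\mathsf B_z$ and $\mathsf B_{z'}$, shrunk by the factor $1-1/\nu$ in its own coordinates $(U,V)$, lies in the other. Such shrinking changes the supremum of a polynomial of degree $O(\nu)$ by a bounded factor. Hence $\|S_{z'}\|\lesssim\|S_z\|$, and subtracting the two estimates \eqref{box} gives
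\[
\|(\psi_{z,i}-\psi_{z',i})\,\partial S_z/\partial V\|\lesssim\rho^4\|S_z\|.
\]
By \eqref{nondeg} and Bernstein's inequality, $|\partial S_z/\partial V|\geq\|S_z\|/4$ on a polydisc of radius comparable to $1/\nu$ inside the unit polydisc. Since $\psi_z-\psi_{z'}$ has degree at most $5$, we obtain
\begin{equation}\label{agree}
|\psi_z(u)-\psi_{z'}(u)|\lesssim\rho^4\qquad\text{for }|u-u(z)|_\infty\leq\rho.
\end{equation}

As $Y$ is affine, there is an algebraic projection $\Pi$ from $Y\times\bC^{N+p}$ onto the pullback of $T_\cX$. For $z\in\cG$ and $|z'-z|\leq\sigma$ put
\[
v_z(z')=\Pi_{y(z')}\big(\psi_z(u(z')),\mathbf e\big).
\]
This is a holomorphic local section of $f^*T_\cX$. By \eqref{value} and Corollary \ref{foliation}(b), the vector $v_z(z)$ lifts $\mathbf e$, and its image in $P^*$ has length $r^{O(1)}$. By \eqref{agree}, $|v_z(z')-v_{z'}(z')|\lesssim\rho^4$ when $z'\in\cG$.
\smallskip

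\textbf{Step 4.} \emph{A maximum principle.}

Let $\omega$ be a holomorphic section of $P$ near $\overline\bD_r$ with $|\omega|\leq1$ on $|z|=r$. We claim that
\begin{equation}\label{center}
|\langle\omega(0),v_0(0)\rangle|\leq r^{O(1)}.
\end{equation}
Since $|f'|\leq1$, the function $\log|\omega|+C|z|^2$ is subharmonic for a fixed $C$. So $\log|\omega(z)|\leq C(r^2-|z|^2)$. Put
\[
\Psi_z(z')=\log^+|\langle\omega(z'),v_z(z')\rangle|+\frac{|z'|^2}{r^2}+r^{-\kappa}\log|g_0(z')|,\qquad\Psi(z)=\Psi_z(z).
\]
The function $\Psi$ is bounded above on $\cG$, and $\Psi(0)\geq0$. Choose $z\in\cG$ where it is within $\rho^4$ of its supremum. If $|g_0(z)|\leq2e^{-\lambda}$, then $\Psi(z)\leq O(r^2)-r^3$, which is impossible. Hence $|g_0|\geq e^{-\lambda}$ on the disc $|z'-z|\leq\sigma$.

Suppose that this disc lies in $\overline\bD_r$. By the submean inequality, some $z'$ on its boundary satisfies $\Psi_z(z')\geq\Psi(z)+\sigma^2/r^2$. Then Step 3 gives $\Psi(z')\geq\Psi(z)+\rho^3/r^2-\rho^{4-o(1)}$, contrary to the choice of $z$. Therefore $|z|\geq r-\sigma$. There $|\omega(z)|\leq2$, so $\Psi(z)\leq O(\log r)$. This proves \eqref{center}.
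\smallskip

\textbf{Step 5.} \emph{The quotient.}

A real analytic loop of positive definite Hermitian matrices has the form $A^*A$, with $A$ holomorphic and invertible near the closed disc (the Wiener--Masani factorization; see \cite[Theorem 8.1.1]{ps86} and use Schwarz reflection). So $P$ has a holomorphic frame $(\omega_l)$ near $\overline\bD_r$ that is orthonormal on $|z|=r$. By \eqref{center},
\[
v_{\mathbf e}=\sum_l\langle\omega_l(0),v_0(0)\rangle\,\omega_l^*
\]
is a holomorphic section of $P^*$ of length $r^{O(1)}$ on $|z|=r$. Its value at $0$ is the class of a lift of $\mathbf e$.

Let $I\subset P_0^*$ be the image of $T_{f(0)}X_t$. Then $\dim I\leq n-1$, since $P$ annihilates $f'(0)\neq0$. The classes of the $v_{\mathbf e}(0)$ span $P_0^*/I$ and do not depend on $r$. Select a basis among them, and let $E\subset P^*$ be the subbundle generically spanned by the selected sections. The length of their wedge product at $0$ is bounded below independently of $r$. So $T(r,E)\geq-O(\log r)$ by \eqref{jensen}. The bundle $Q=P^*/E$ has rank $\dim I$, and $T(r,Q)\leq-T(r,P)+O(\log r)$. We take $r=r_j$ and conclude by Corollary \ref{foliation}(a).
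\end{proof}

\section{Proofs}\label{proofs}

We return to the notation of the introduction. Let $S_k$ be the space of forms of degree $k$ on $\bP^n$, and let $B\subset S_d$ be the set of forms defining smooth hypersurfaces. Let $\cX\to B$ be the family of the covers $X_F$, and let $\cD=\{w=0\}\subset\cX$ be the family of the branch loci $D_F$. From now on $\cO(1)$ and $T(r)$ refer to the hyperplane class of $\bP^n$. We have
\[
K_{X_F}=\cO(d-e-n-1),\qquad K_{D_F}=\cO(d-n-1).
\]

\begin{lem}\label{lines}
Let $F$ be general.
\begin{enumerate}[label=(\alph*)]
\item If neither condition of Theorem \ref{main2} holds, the preimage in $X_F$ of some line has a component of geometric genus at most $1$.
\item If $d-e=2n$ and $m$ is prime to $6$, the preimage of every line is Brody hyperbolic.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $F$ has roots of multiplicities $k_1,\dots,k_s$ on a line $\ell$. The normalization of each component of $\pi^{-1}(\ell)$ is a Galois cover of $\ell$ with ramification indices $m_i=m/\gcd(m,k_i)$. Its genus is at most $1$ exactly when $\sum(1-1/m_i)\leq2$.

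The binary forms with these multiplicities make up a smooth variety $\Gamma$ of codimension $c=d-s$, and lines depend on $2n-2$ parameters. So if $c>2n-2$, a general $F$ has no such line. If $c\leq2n-2$, take distinct $a_i$ and consider
\[
F_0=\prod_i(x_1-a_ix_0)^{k_i}+\sum_{0\leq j<c/2}x_{j+2}\,x_1^{2j}x_0^{d-1-2j}.
\]
First-order motions of the line $x_2=\dots=x_n=0$ change the restriction of $F_0$ by arbitrary combinations of the monomials $x_1^ix_0^{d-i}$ with $i<c$. These span a complement of the tangent space of $\Gamma$, which consists of the multiples of $\prod(x_1-a_ix_0)^{k_i-1}$. By the implicit function theorem, every $F$ near $F_0$ has a line with the given multiplicities. Hence so does a general $F$.

For (a) we use the following multiplicities, each with $c\leq2n-2$:
\begin{itemize}
\item if $d-e\leq2n-1$: take $m$ repeated $e-1$ times, then $m-1$ and $1$;
\item if $d-e=2n$ and $3\mid m$: take $m$ repeated $e-1$ times and $m/3$ three times;
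\item if $d-e=2n$ and $2\mid m$, so that $e$ is even: take $m$ repeated $e-2$ times and $m/2$ four times.
\end{itemize}
The components are rational in the first case and elliptic in the other two.

In (b), the dimension count shows that $F$ vanishes identically on no line and has at least $d-2n+2=e+2$ distinct roots on each. If at most two of the $k_i$ were not divisible by $m$, there would be at most $e+1$ roots. So at least three of the $m_i$ exceed $1$. They are at least $5$, and $\sum(1-1/m_i)\geq12/5$.
\end{proof}

Let $\cZ$ be $\cX$ or $\cD$. For $A\in S_{d-1}$ and $\lambda,\mu\in S_1$, let $\xi(A,\lambda,\mu)$ be the section of $T_\cZ(1)$ that fixes $(x,w)$ and moves $F$ in the direction $(\lambda(x)\mu-\mu(x)\lambda)A$. The group $\mathrm{GL}_{n+1}$ acts on $\cZ$. Let $\Xi$ be the finite set consisting of the sections $\xi(A,x_i,x_j)$ with $A$ a monomial, and the sections $x_i\zeta$ with $\zeta$ in a basis of $\mathfrak{gl}_{n+1}$. The following is the usual argument of \cite{cle86,ein88,voi96}.

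\begin{lem}\label{fields}
The set $\Xi$ spans $T_\cX(1)$ on $\cX\setminus\cD$, and it spans $T_\cD(1)$ on $\cD$. If $d-e\geq2n$ and $F$ is generic, then $X_F$ contains no rational curve.
\end{lem}

\begin{proof}
The group is transitive on the pairs $(x,w)$ with $w\neq0$, and on those with $w=0$. The sections $\xi$ span the forms vanishing at $x$, which are the directions fixing $(x,w)$. This proves the first assertion.

Let $g:\bP^1\to X_F$ be non-constant. Put $\cZ=\cD$ if its image lies in $\cD$, and $\cZ=\cX$ otherwise. Let $Z_F$ be the fiber of $\cZ$, of dimension $n'$, and write $K_{Z_F}=\cO(k)$. Then $k\geq n'-1$. As $F$ is generic, $g$ extends to a family of maps to the fibers of $\cZ$ over an \'etale neighborhood of $F$. The cokernel $N$ of $T_{\bP^1}\oplus(S_d\otimes\cO)\to g^*T_\cZ$ has rank $n'-1$ and degree $-k\deg g-2$. So $N(1)$ has negative degree. But it is generically generated by $\Xi$, a contradiction.
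\end{proof}

\begin{lem}\label{moving}
Assume that the preimage in $X_F$ of every line is Brody hyperbolic. Then there is a constant $C$ with the following property. Let $f$ be a Brody curve in $X_F$, let $r\geq2$, and let $L$ be a Hermitian line bundle on $\overline\bD_r$. Let $p=(p_{ij})$ be sections of $L$ which, where they do not all vanish, are the Pl\"ucker coordinates of a line through $\pi(f(z))$. If $|p|\leq1$ on $|z|=r$ and $p(0)\neq0$, then
\[
T(r/2)\leq C\big(T(r,L)-\log|p(0)|+\log r\big).
\]
\end{lem}

\begin{proof}
The sections define a holomorphic map $\ell$ to the Pl\"ucker space $\bP^q$. Fix $3q+1$ hyperplanes of $\bP^q$ in general position. Some $2q+1$ of them stay at a fixed positive distance from $\ell(0)$. Let $S$ be the preimage of their union. By \eqref{jensen}, its counting function satisfies $N(r,S)\leq C(T(r,L)-\log|p(0)|+1)$.

The complement of $2q+1$ hyperplanes in general position is hyperbolically embedded in $\bP^q$ \cite{gre77}. So for $s\leq r$ the map $\ell$ is Lipschitz, with a uniform constant, for the Poincar\'e metric of $\bD_s\setminus S$. The same holds for $f$. Otherwise we could pass to universal covers and apply Brody's reparametrization lemma to the maps $(f,\ell)$. In the limit $\ell$ would be constant, and we would obtain a non-constant entire curve in the preimage of a line.

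If $k$ points are removed from the unit disc, the Poincar\'e area of $\bD_{1/2}$ is $O(k+1)$. Indeed, the density $\varrho$ of the metric satisfies $\Delta\log\varrho=\varrho^2-2\pi\sum\delta_a$, where $a$ runs over the removed points. It lies between $2$ and twice the inverse of the distance to the boundary and these points. It suffices to pair the equation with a fixed cutoff function.

Hence the area of $f$ on $\bD_{s/2}$ is at most $C(\#(S\cap\bD_s)+1)$. Integrate against $ds/s$ from $1$ to $r$.
\end{proof}

\begin{emp}[\textit{Proof of Theorem \ref{main2}}]
If neither condition holds, a general $X_F$ is not Brody hyperbolic by Lemma \ref{lines}(a). Since hyperbolicity is open, no $X_F$ is.

Now assume that one of the conditions holds. For $n=1$ this means $d-e\geq3$, and $X_F$ is a curve of genus at least $2$. Let $n\geq2$. By Lemma \ref{fields}, Theorem \ref{transfer} applies to both $\cX$ and $\cD$. Take $F$ outside the two null sets and general in the sense of Lemma \ref{lines}. It suffices to show that $X_F$ is Brody hyperbolic.

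Suppose that $f$ is a Brody curve in $X_F$. After a translation, the origin is general for $f$. Put $\cZ=\cD$ if $f(\bC)\subset D_F$. Otherwise put $\cZ=\cX$; in that case $f(0)\notin D_F$. Write $K_{Z_F}=\cO(k)$. Since $T(r)=O(r^2)$, the set of radii with
\begin{equation}\label{doubling}
T(r)\leq5\,T(r/2)
\end{equation}
is unbounded. Fix a small $\eps>0$. Theorem \ref{transfer} gives arbitrarily large $r$ in this set and quotients $Q$ of $f^*T_\cZ$, of rank $b\leq\dim Z_F-1$, such that $L=\det(Q(1))$ satisfies
\[
T(r,L)\leq(b-k+\eps)T(r).
\]

The sections in $\Xi$ are bounded on $Z_F$, and they span $T_\cZ(1)$ at $f(0)$. By compactness of the Grassmannian, we can choose $\xi_1,\dots,\xi_b\in\Xi$ so that the length at $0$ of the section $\xi_1\wedge\dots\wedge\xi_b$ of $L$ is bounded below independently of $r$. By \eqref{jensen}, $T(r,L)\geq-O(1)$. Therefore $b\geq k$. This is impossible if $\cZ=\cD$, where $k\geq n$. It is also impossible if $d-e\geq2n+1$.

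In the remaining case, $\cZ=\cX$, $d-e=2n$, the integer $m$ is prime to $6$, and $b=k=n-1\geq1$. Thus $T(r,L)\leq\eps T(r)$. If $\xi_1=x_i\zeta$, then the section $\zeta\wedge\xi_2\wedge\dots\wedge\xi_b$ gives $T(r,L(-1))\geq-O(1)$, which is absurd. So $\xi_1$ is one of the sections $\xi(A,x_i,x_j)$. For this $A$ and all $i,j$, consider the sections
\[
p_{ij}=\xi(A,x_i,x_j)\wedge\xi_2\wedge\dots\wedge\xi_b
\]
of $L$. They are uniformly bounded, and $|p(0)|$ is bounded below. By the definition of $\xi$ we have $x_ip_{jl}+x_jp_{li}+x_lp_{ij}=0$ at $x=\pi(f(z))$. So they are the Pl\"ucker coordinates of a line through this point. Lemmas \ref{lines}(b) and \ref{moving} give
\[
T(r/2)\leq C\eps\,T(r)+O(\log r),
\]
with $C$ independent of $\eps$. For $\eps<1/(5C)$ this contradicts \eqref{doubling}, since $\log r=o(T(r))$.
\qed
\end{emp}

\begin{emp}[\textit{Proof of Theorem \ref{main}}]
For $m=2$ we have $d-e=d/2$, and the second condition of Theorem \ref{main2} never holds. The first reads $d\geq4n+2$.
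\qed
\end{emp}

Taking $e=1$ in Theorem \ref{main2} gives the following. For $n=2$ the condition is $d\geq5$; composite $d\geq10$ was treated in \cite[Theorem 5.3]{liu17}.

\begin{cor}\label{cychyp}
There is a smooth Brody hyperbolic hypersurface of the form $x_{n+1}^d=F(x_0,\dots,x_n)$ in $\bP^{n+1}$ if and only if $d\geq2n+2$, or $d=2n+1$ and $3\nmid d$.
\end{cor}

\begin{rem}\label{finalrmk}
\begin{enumerate}[label=(\alph*)]
\item In the range of Theorem \ref{main2}, the real forms that are singular or give a non-hyperbolic cover make up a closed cone of measure zero. So the proportion of integral forms with coefficients in $[-R,R]$ that give a smooth Brody hyperbolic cover tends to $1$ as $R\to\infty$. In particular there are examples over $\bQ$, although the proof does not exhibit one.
\item One expects that in the same range the hyperbolic $X_F$ contain a non-empty Zariski open set. Our argument does not give this, nor the corresponding statement for very general $F$. The only non-algebraic condition imposed on $F$ is that it avoid the sets $\limsup_\nu\cB_\nu$ in the proof of Theorem \ref{transfer}. For $n=2$, the results of \cite{ghx-surf} make this condition unnecessary.
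\end{enumerate}
\end{rem}

\end{document}
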